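\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbf A}
\newcommand{\rH}{\mathrm H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Yb}{\overline Y}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}

\title[Square-root bounds for congruence subgroups]{Square-root bounds for the high-dimensional cohomology of congruence subgroups}
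\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the top-dimensional cohomology of a principal congruence subgroup of $\SL_n(\Z)$ of prime power level, with coefficients in any field, has dimension equal to the square root of the index up to a factor exponential in $n$. At every level, its interior part is at most exponential in $n$. We deduce the top-degree case of the Calegari--Geraghty vanishing conjecture for $\GL_n$ over $\Q$ when $n$ is large compared with the level. We also show that mod $p$ top cohomology grows in the $p$-adic tower like the index to the power $\frac12+o(1)$, and that mod $p$ homology growth in this tower vanishes for large $n$ in the first three degrees beyond the known range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the cohomology of congruence subgroups of $\SL_n(\Z)$ in the highest degrees, torsion included. We prove a structure theorem for modular symbols that satisfy a congruence condition (Proposition~\ref{prop:structure}). We use it to determine the order of growth of the top cohomology and to show that almost all of this cohomology is visible at the boundary. We then give applications to Hecke eigensystems and to $p$-adic towers.

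\subsection{Cohomology of congruence subgroups}
For $N\ge3$, let $\Gamma_n(N)$ be the kernel of $\SL_n(\Z)\to\SL_n(\Z/N)$. Its index is about $N^{n^2-1}$. Borel--Serre \cite{BoSe} showed that its cohomological dimension is $\nu=\binom n2$ and that
\begin{equation}\label{eq:duality}
\rH^{\nu-j}(\Gamma_n(N);\bk)\cong \rH_j(\Gamma_n(N);\St_n\otimes\bk)
\end{equation}
for any field $\bk$, where $\St_n$ is the Steinberg module of $\GL_n(\Q)$.

The integral top cohomology was computed at level $3$ by Lee--Szczarba \cite{LS}, who found that it has rank $3^\nu$, and at level $5$ by Miller--Patzt--Putman \cite{MPP}. For larger primes there are lower bounds \cite{Par,MPP}. The theorem of Ash--Rudolph \cite{AR} gives an upper bound at every level, but this bound is $N^{n^2-o(n^2)}$, essentially the index. Miller--Nagpal--Patzt \cite{MNP} conjectured representation stability in each codimension, and proved finite generation in codimension one at level $3$. Their conjecture would bound each codimension in terms of the top cohomology, whose size was itself unknown. With complex coefficients one can use automorphic forms, as in \cite{Deng,Sca}, but these do not see torsion. Our first theorem holds in every characteristic.

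\begin{theorem}\label{thm:growth}
Let $N\ge3$ be a prime power. There is a constant $C=C(N)$ such that, for every field $\bk$ and every $n\ge2$,
\[
N^{\binom n2}\ \le\ \dim_\bk \rH^{\nu}(\Gamma_n(N);\bk)\ \le\ C^n N^{\binom n2}.
\]
\end{theorem}

In particular, $\rH^\nu(\Gamma_n(N);\Z)$ is generated by $C^nN^{\binom n2}$ elements. The {\bf interior cohomology} $\rH^\nu_!$ is the kernel of restriction to the Borel--Serre boundary. It is far smaller.

\begin{theorem}\label{thm:interior}
Let $N\ge3$ be any integer. There is a constant $C=C(N)$ such that $\dim_\bk\rH^\nu_!(\Gamma_n(N);\bk)\le C^n$ for every field $\bk$ and every $n\ge2$.
\end{theorem}

Let $X_n(N)$ be the adelic locally symmetric space of $\GL_n$ over $\Q$ of principal level $N$. The Hecke operators at primes not dividing $N\ell$ act on its mod $\ell$ cohomology. Call a maximal ideal $\fm$ of this Hecke algebra {\bf non-Eisenstein} if the mod $\ell$ cohomology of the boundary vanishes after localization at $\fm$. This holds whenever the Galois representation attached to $\fm$ by Scholze \cite{Sch} is absolutely irreducible \cite[\S4]{NT}. Calegari--Geraghty \cite{CG} conjectured that the cohomology localized at such an ideal is concentrated in a short range of degrees near $n^2/4$. Borel--Serre duality gives vanishing above degree $\nu$. We prove vanishing in degree $\nu$.

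\begin{theorem}\label{thm:hecke}
Let $N\ge3$. There is an $n_0=n_0(N)$ such that $\rH^\nu(X_n(N);\F_\ell)_\fm=0$ for all $n\ge n_0$, all primes $\ell$, and all non-Eisenstein ideals $\fm$.
\end{theorem}

\subsection{Growth in $p$-adic towers}
We now fix $n$ and let the level grow. The trivial bound on a mod $p$ Betti number of $\Gamma_n(p^r)$ is $O(p^{r(n^2-1)})$. Improving it amounts to bounding the dimension of completed homology, which is the subject of the conjectures of Calegari--Emerton \cite{CE}. See Marshall \cite{Mar} for $\GL_2$. We obtain the optimal exponent in top degree, asymptotically in $n$.

\begin{theorem}\label{thm:tower}
Let $p$ be a prime. For each $n\ge2$ there is an integer $d_p(n)$ such that
\[
\dim \rH^\nu(\Gamma_n(p^r);\F_p)\asymp p^{\,r\,d_p(n)}\qquad(r\to\infty).
\]
We have $\binom n2\le d_p(n)\le(\tfrac12+o(1))\,n^2$ as $n\to\infty$.
\end{theorem}

For higher codimension we use the apartment monoid $\bA$ of \cite{MNP}, over which the Steinberg modules of $\Z$ form a module $\St$. Consider the condition
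\begin{itemize}
\item[$(\mathrm F_j)$] $\Tor_i^{\bA}(\Z,\St)$ is supported in finitely many ranks for each $i\le j$.
\end{itemize}
It holds for $j\le2$ by work of Bykovskii \cite{Byk} and Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW}; see \S\ref{sec:codim}.

\begin{theorem}\label{thm:codim}
Let $j\le2$, or more generally assume $(\mathrm F_j)$. Put $\theta=1-\frac1{2j+2}$.
\begin{enumerate}
\item[(a)] For a prime power $N\ge3$ and any field $\bk$, we have $\dim\rH^{\nu-j}(\Gamma_n(N);\bk)\le C^nN^{\theta n^2}$, where $C=C(N,j)$.
\item[(b)] For a prime $p$, $\epsilon>0$ and $n\ge n_0(p,j,\epsilon)$, we have $\dim\rH^{\nu-j}(\Gamma_n(p^r);\F_p)=O(p^{r(\theta+\epsilon)n^2})$.
\item[(c)] For a prime $p$, $n\ge n_0(p,j)$ and $i\le n-1+j$, we have
\[
\frac{\dim\rH_i(\Gamma_n(p^r);\F_p)}{[\SL_n(\Z):\Gamma_n(p^r)]}=O\big(p^{-r(n-1)}\big).
\]
\end{enumerate}
\end{theorem}

Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} proved the bound in (c) for $i\le n-2$, for all levels and all fields. Their method stops there because of the connectivity of the Tits building. Part (c) adds the degrees $n-1$, $n$ and $n+1$ unconditionally. We know of no earlier proof that mod $p$ homology growth vanishes in these degrees for large $n$.

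\begin{remark}
We do not prove the stability conjecture of \cite{MNP}. Theorem~\ref{thm:codim} is conditional for $j\ge3$, and we do not expect its exponent $\theta$ to be sharp for $j\geq1$; at level $3$ and $j=1$, \cite[Corollary~1.2]{MNP} is better than (a). All of our thresholds $n_0$ depend on the level or on $p$, and they are very large.
\end{remark}

\subsection{Modular symbols with a congruence condition}
Fix a surjection $\chi\colon\Z^n\to\Z/N$. Every interior class is a sum of symbols $[x_1,\dots,x_n]$ with $\chi(x_i)=1$ for all $i$. We run the Ash--Rudolph algorithm \cite{AR} without leaving this set of vectors. It can get stuck, but only on symbols that are unimodular outside a summand $W$ of bounded rank.

Such a symbol depends a priori on a complement of $W$. Counting all complements gives nothing close to a square root. The main point of the paper is that, modulo simpler symbols, high enough finite differences in the choice of complement vanish. So the stuck symbols are built by parabolic induction from small pieces. They can then be detected by the coproduct on Steinberg modules, which was studied in \cite{AMP,BCGP}.

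\subsection*{Outline of the paper}
In \S\ref{sec:prelim}, we set up symbols and the coproduct. In \S\ref{sec:structure}, we prove the structure theorem, and in \S\ref{sec:top} we deduce Theorems~\ref{thm:growth} and~\ref{thm:interior}. Theorem~\ref{thm:hecke} is proved in \S\ref{sec:hecke}, and Theorems~\ref{thm:tower} and~\ref{thm:codim} in \S\ref{sec:towers}. We close with open problems in \S\ref{sec:questions}.

\section{Steinberg modules of marked lattices}\label{sec:prelim}

In this section, we fix notation and lift interior classes to symbols with a congruence condition. Fix $N\ge3$ and a field $\bk$, which is the coefficient ring throughout. The letter $C$ denotes a constant that depends only on $N$ and may change from line to line.

\subsection{Symbols}
A {\bf lattice} is a free abelian group $V$ of finite rank. Let $\Gamma(V)$ be the kernel of $\GL(V)\to\GL(V/NV)$. Unless stated otherwise, $V$ has rank $n$ and $\Gamma=\Gamma(V)$. Put $g_n=[\GL(V):\Gamma]$. Then $g_0=1$, and for $n\ge1$ the ratio $g_n/N^{n^2-1}$ lies between two positive absolute constants.

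For a subgroup $H\subset \GL(V)$, the number of $\Gamma$-orbits on $\GL(V)/H$ is $g_n/[H:H\cap\Gamma]$. So there are $g_n/(g_tg_{n-t})$ orbits of decompositions $V=V'\oplus V''$ with $\rank V'=t$, and
\begin{equation}\label{eq:orbits}
\#\{\Gamma\text{-orbits of summands of rank }t\}\le CN^{t(n-t)}.
\end{equation}

Let $\cT(V)$ be the poset of proper nonzero summands of $V$. Put $\St(V)=\widetilde\rH_{n-2}(\cT(V))$ and $\St(0)=\bk$. This module is spanned by the apartment classes, or {\bf symbols}, $[x_1,\dots,x_n]$ with $x_i\in V\setminus0$ \cite{LS}. A symbol is alternating, depends only on the lines $\Q x_i$, and is zero if the $x_i$ are dependent. For every $w\ne0$ we have
\begin{equation}\label{eq:insert}
[x_1,\dots,x_n]=\sum_{i=1}^n[x_1,\dots,x_{i-1},w,x_{i+1},\dots,x_n].
\end{equation}
We call this {\bf inserting} $w$. Concatenation defines a product $\St(V')\otimes\St(V'')\to\St(V'\oplus V'')$.

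\begin{theorem}[Bykovskii \cite{Byk}]\label{thm:byk}
$\St(V)$ is generated by the symbols of bases of $V$. A complete set of relations is that these symbols are alternating, are unchanged by $x_1\mapsto-x_1$, and satisfy
\[
[x_1,x_2,\dots]=[x_1+x_2,x_2,\dots]+[x_1,x_1+x_2,\dots].
\]
\end{theorem}

Put $B(V)=\St(V)_\Gamma$ and $b(n)=\dim B(V)$. By \eqref{eq:duality}, $B(V)\cong\rH^\nu(\Gamma;\bk)$.

\subsection{Markings and the coproduct}
A {\bf marking} of $V$ is a surjection $\chi\colon V\to\Z/N$. It is fixed by $\Gamma$. Put
\[
X=\chi^{-1}(1),\qquad V_0=\ker\chi .
\]
A summand $W$ is {\bf marked} if $\chi(W)=\Z/N$. Equivalently, $W\otimes\Q$ is nonzero and spanned by elements of $X$. Let $\cT_X(V)\subset\cT(V)$ be the subposet of marked summands. Let $Y(V)\subset\St(V)$ be the span of the {\bf $X$-symbols}, meaning those with all entries in $X$, and put $\Yb(V)=Y(V)_\Gamma$.

The homology of $\cT_X(V)$ is computed by the argument of Lee--Szczarba \cite[\S3]{LS}. Inside the full simplex on $X$, the subcomplex of non-spanning sets is homotopy equivalent to $\cT_X(V)$, by Quillen's Theorem~A, and it contains the $(n-2)$-skeleton. Also $\dim\cT_X(V)=n-2$. Hence the reduced homology of $\cT_X(V)$ is $Y(V)$, concentrated in degree $n-2$.

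The link of a marked summand $W$ in $\cT_X(V)$ is $\cT_X(W)*\cT(V/W)$. Restricting top cycles to this link gives, after normalizing a sign, the {\bf coproduct}
\[
\Delta_W\colon Y(V)\to Y(W)\otimes\St(V/W).
\]
If $W$ has rank $t$ and contains $x_1,\dots,x_t$, then $\Delta_W[x_1,\dots,x_n]=[x_1,\dots,x_t]\otimes[x_{t+1},\dots,x_n]$. If $W\otimes\Q$ is not spanned by entries of a symbol, then $\Delta_W$ kills that symbol. Summing over the $\Gamma$-orbit of $W$ gives
\[
\overline\Delta_W\colon\Yb(V)\to\Yb(W)\otimes B(V/W).
\]
The same formulas define compatible maps $B(V)\to B(W)\otimes B(V/W)$. An element of $\Yb(V)$ is {\bf primitive} if it is killed by $\overline\Delta_W$ for all proper marked summands $W$.

\begin{lemma}\label{lem:lift}
For $n\ge2$, every element of $\rH^\nu_!(\Gamma;\bk)\subset B(V)$ is the image of a primitive element of $\Yb(V)$.
\end{lemma}

\begin{proof}
The Borel--Serre boundary is equivariantly equivalent to $\cT(V)$ \cite{BoSe}. So Lefschetz duality identifies $\rH^\nu_!$ with the image of the map of equivariant homology groups
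\[
\rH_{n-1}(\Gamma)\to\rH^\Gamma_{n-1}(\mathrm{pt},\cT(V))=B(V).
\]
This map factors through $\rH_{n-1}^\Gamma(\mathrm{pt},\cT_X(V))=\Yb(V)$. Let $\cT'\subset\cT_X(V)$ be obtained by deleting the vertices of rank $t$. The homology of $(\cT_X(V),\cT')$ is $\bigoplus_WY(W)\otimes\St(V/W)$, concentrated in degree $n-2$. Up to sign, the maps $\overline\Delta_W$ with $\rank W=t$ are the components of
\[
\rH^\Gamma_{n-1}(\mathrm{pt},\cT_X(V))\xrightarrow{\ \partial\ }\rH^\Gamma_{n-2}(\cT_X(V))\to\rH^\Gamma_{n-2}(\cT_X(V),\cT').
\]
The map $\partial$ kills the image of $\rH_{n-1}(\Gamma)$.
\end{proof}

\section{The structure theorem}\label{sec:structure}

In this section, we filter $\Yb(V)$ and compute the associated graded.

\subsection{The filtration by type}
Let $x_1,\dots,x_n\in X$ be independent, with rational dual basis $x_1^*,\dots,x_n^*$. Their {\bf index} is $d=[V:\sum\Z x_i]$. Their {\bf support} is the set of $i$ such that $x_i^*$ is not integral on $V$. If the support has $s$ elements, we say that the $X$-symbol has {\bf type} $(d,s)$. We order types by
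\[
(d',s')<(d,s)\quad\text{if }d'<d,\ \text{ or if }d'=d\text{ and }s'>s .
\]
Note that a \emph{larger} support counts as simpler. Since $s\le n$, this is a well-ordering, with least element $(1,0)$. Let $\Yb_{\le\tau}(V)$ be the span in $\Yb(V)$ of the symbols of type at most $\tau$. Define $\Yb_{<\tau}(V)$ likewise, and put
\[
Q_\tau(V)=\Yb_{\le\tau}(V)/\Yb_{<\tau}(V).
\]

\begin{lemma}\label{lem:AR}
If $d>N$ or $s>2N$, then $Q_{(d,s)}(V)=0$.
\end{lemma}

\begin{proof}
It is enough to find $w\in X$ with $|x_i^*(w)|<1$ for all $i$, since inserting $w$ then lowers the index. Represent the elements of $V/\sum\Z x_i$ by vectors with coordinates in $[0,1)$.

If $d>N$, two representatives have the same value of $\chi$. Their difference $w_0$ is nonzero, lies in $V_0$, and has coordinates in $(-1,1)$. After changing its sign, we may assume that $x_i^*(w_0)<0$ for some $i$. Take $w=w_0+x_i$.

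Now suppose $s>2N$. Each $x_i^*$ in the support is nonzero on at least half of the representatives. So some representative has more than $N$ nonzero coordinates. Subtracting $x_i$ for a suitable set of fewer than $N$ of these coordinates makes $\chi$ equal to $1$.
\end{proof}

Call $\tau=(d,s)$ {\bf stuck} if $2\le d\le N$ and $1\le s\le2N$. There are at most $2N^2$ stuck types. For the rest of this section, fix a stuck type $\tau=(d,s)$ and write $Q=Q_\tau$.

A {\bf core} is an independent tuple $v_1,\dots,v_s\in X$ that has type $\tau$ in the summand $W$ that it spans rationally. After reordering, the symbols of type $\tau$ are exactly the symbols $[v_1,\dots,v_s,u_1,\dots,u_{n-s}]$, where the $v_i$ form a core and the $u_j\in X$ project to a basis of $V/W$.

Let $W'$ be a marked summand, and consider a symbol of index $d$ with a nonzero term $\alpha\otimes\beta$ under $\Delta_{W'}$. The indices of $\alpha$ in $W'$ and of $\beta$ in $V/W'$ have product $d$. If $\alpha$ has index $d$, then the entries of $\beta$ form a basis of $V/W'$, so they lie outside the support, and $\alpha$ has the same type as the original symbol. Hence the coproduct induces
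\begin{equation}\label{eq:grcoproduct}
\overline\Delta_{W'}\colon Q(V)\to Q(W')\otimes B(V/W'),
\end{equation}
and only summands that contain the core contribute. In the other direction, let $u_1,\dots,u_l\in X$ project to a basis of $V/W'$. Appending the $u_j$ preserves types, and $\Gamma(W')$ extends to $V$ fixing the $u_j$. So we get a map $Q(W')\to Q(V)$.

\begin{proposition}\label{prop:structure}
For each marked lattice $V$ there is a subspace $E(V)\subset Q(V)$ with the following properties.
\begin{enumerate}
\item[(a)] $\dim E(V)\le C^{\rank V}$.
\item[(b)] $Q(V)$ has a finite filtration with associated graded $\bigoplus_{W'}E(W')\otimes B(V/W')$, where $W'$ runs over representatives of the $\Gamma$-orbits of marked summands of rank at least $s$.
\item[(c)] If $x\in Q(V)$ is killed by \eqref{eq:grcoproduct} for all proper marked $W'$, then $x\in E(V)$.
\end{enumerate}
\end{proposition}

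\subsection{Subdivision relations}
Fix a core $v_1,\dots,v_s$ spanning $W$. For a summand $W'\supset W$, a {\bf $W'$-frame} is a tuple in $V_0$ that projects to a basis of $V/W'$. Every basis of $V/W'$ lifts to one, since $W'$ is marked. For a $W$-frame $c$, put
\[
\langle c_1,\dots,c_{n-s}\rangle=[v_1,\dots,v_s,\,v_1+c_1,\dots,v_1+c_{n-s}]\in Q(V).
\]
This is alternating in the $c_j$. We write $c[j\to w]$ for the tuple $c$ with $c_j$ replaced by $w$.

\begin{definition}
A {\bf tower} of height $t$ is a sequence $e$ of pairs $(a_1,a_1'),\dots,(a_t,a_t')$ in $V_0$ such that $a_1,\dots,a_t$ extend to a $W$-frame and
\[
a_i'\equiv\pm a_i\pmod{W\oplus\Z a_1\oplus\dots\oplus\Z a_{i-1}}.
\]
Put $W_e=W\oplus\Z a_1\oplus\dots\oplus\Z a_t$. For a $W_e$-frame $c$, define $\langle e;c\rangle$ recursively by $\langle\emptyset;c\rangle=\langle c\rangle$ and
\[
\langle e,(a,a');c\rangle=\langle e;a',c\rangle-\langle e;a,c\rangle .
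\]
Let $m\ge0$ and $\eta\in W_e\cap V_0$. We say that {\bf $e$ satisfies $R_m(\eta)$} if every $W_e$-frame $c$ of length at least $m$ satisfies
\[
\langle e;c\rangle=\sum_{j=1}^m\big\langle e;\,c[j\to c_1+\dots+c_m+\eta]\big\rangle .
\]
\end{definition}

Thus $R_m(0)$ is the stellar subdivision of a simplicial cone, and $R_0(\eta)$ says that $\langle e;c\rangle=0$ for all $c$. By alternation, $R_m(\eta)$ may be applied to any $m$ entries of $c$. In particular, it passes from $e$ to every extension of $e$. We will also use that
\begin{equation}\label{eq:periodic}
\langle e;c\rangle\text{ is unchanged if an element of }NW_e\text{ is added to some }c_j .
\end{equation}
Indeed, this change is realized by an element of $\Gamma$ that fixes $W_e$ and the other entries of $c$.

\begin{lemma}\label{lem:initial}
The empty tower satisfies $R_2(0)$. Moreover, $W\cap V_0$ is generated by at most $3N$ vectors $\eta$, depending only on the core, for each of which the empty tower satisfies $R_{m(\eta)}(\eta)$ with $2\le m(\eta)\le N+1$.
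\end{lemma}

\begin{proof}
Put $u_j=v_1+c_j$. First insert $w=u_1+u_2-v_i\in X$. The term in which $w$ replaces $v_i$ has index $d$. In its dual basis, $v_i^*,u_1^*,u_2^*$ are replaced by $-v_i^*,\ u_1^*+v_i^*,\ u_2^*+v_i^*$, none of which is integral. So this term has type $(d,s+2)$ and vanishes in $Q(V)$. The remaining two terms give $R_2(v_1-v_i)$. The case $i=1$ is $R_2(0)$.

Next, let $\omega$ be one of the $d$ elements of $W$ whose coordinates in $v_1,\dots,v_s$ lie in $[0,1)$. Choose $m$ with $2\le m\le N+1$ and $\chi(\omega)+m=1$. Insert $w=\omega+u_1+\dots+u_m\in X$. The terms in which $w$ replaces some $v_i$ are zero or have smaller index. The other terms give $R_m(\eta_\omega)$, where $\eta_\omega=\omega+(m-1)v_1$.

Every element of $W\cap V_0$ is congruent to some $\eta_\omega$ modulo $V_0\cap\sum\Z v_i$. The latter group is generated by the $v_1-v_i$ and $\eta_0=Nv_1$.
\end{proof}

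\begin{lemma}\label{lem:rules}
Let $e$ be a tower, let $m,m'\ge1$, and put $M=N^2+1$.
\begin{enumerate}
\item[(a)] If $e$ satisfies $R_m(\eta)$ and $R_{m'}(\eta')$, then it satisfies $R_{m+m'-1}(\eta+\eta')$. In particular, $e$ satisfies $R_m(0)$.
\item[(b)] If $e$ satisfies $R_m(\eta)$, then its extension by $(a,a+\eta)$ satisfies $R_{m-1}(a+\eta)$.
\item[(c)] The extension of $e$ by $(a,-a)$ satisfies $R_1(a)$.
\item[(d)] Suppose that $e$ satisfies $R_m(\eta)$ with $m\le N+1$. If an extension $e'$ of $e$ has $M$ new pairs of the form $(a,a+\eta)$, then $\langle e';c\rangle=0$ for all $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $e$, and the entries that are not involved, from the notation.

(a) Take entries $y=(y_1,\dots,y_{m'})$ and $z=(z_1,\dots,z_{m-1})$. Put $y'=\sum y_i+\eta'$ and $w=y'+\sum z_j+\eta$. Apply $R_{m'}(\eta')$ to $y$, and then $R_m(\eta)$ to $(y',z)$ in each term:
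\[
\langle y,z\rangle=\sum_i\langle y[i\to y'],z\rangle=\sum_i\langle y[i\to w],z\rangle+\sum_j\sum_i\langle y[i\to y'],z[j\to w]\rangle .
\]
By $R_{m'}(\eta')$ again, the inner sum equals $\langle y,z[j\to w]\rangle$. This is the desired relation. The last claim follows from $R_1(0)$, which is trivial, and $R_2(0)$.

(b) Put $w=a+\eta+c_1+\dots+c_{m-1}$. The relations $R_m(\eta)$ and $R_m(0)$ give, respectively,
\[
\langle a,c\rangle=\langle w,c\rangle+\sum_{j<m}\langle a,c[j\to w]\rangle,\qquad
\langle a+\eta,c\rangle=\langle w,c\rangle+\sum_{j<m}\langle a+\eta,c[j\to w]\rangle .
\]
Subtract the first equation from the second.

(c) By $R_2(0)$, we have $\langle a,c\rangle=\langle a+c,c\rangle+\langle a,a+c\rangle$ and $\langle-a,a+c\rangle=\langle c,a+c\rangle+\langle-a,c\rangle$. Add these equations and use alternation.

(d) By (a), $e$ satisfies $R_{1+i(m-1)}(i\eta)$ for $0\le i<N$, and hence $R_M(i\eta)$. By \eqref{eq:periodic}, it satisfies $R_M(i\eta)$ for all $i\in\Z$. Let $c$ be a $W_e$-frame and put $w=c_1+\dots+c_M$. For $\varepsilon\in\{0,1\}^M$, let $c^\varepsilon$ be obtained by adding $\varepsilon_j\eta$ to $c_j$ for each $j\le M$, and put $|\varepsilon|=\sum\varepsilon_j$. Then $R_M(-|\varepsilon|\eta)$ reads
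\[
\langle c^\varepsilon\rangle=\sum_{j=1}^M\langle c^\varepsilon[j\to w]\rangle .
\]
The $j$th term does not depend on $\varepsilon_j$. Therefore $\sum_\varepsilon(-1)^{|\varepsilon|}\langle c^\varepsilon\rangle=0$. Expanding the other new pairs of $e'$ writes every symbol of $e'$ as a combination of such sums.
\end{proof}

\subsection{Admissible towers}
We now define {\bf admissible} towers recursively. Each carries a list of {\bf directions}, and each direction has a {\bf weight}. The empty tower is admissible. Its directions are the vectors $\eta$ of Lemma~\ref{lem:initial}, with weights $m(\eta)$. An admissible tower can be extended in two ways, in both cases keeping its directions.
\begin{itemize}
\item Append a {\bf sign pair} $(a,-a)$.
\item Append a {\bf shear pair} $(a,a+\eta)$, where $\eta$ is a direction of weight $m\ge1$. This creates a new direction $a+\eta$ of weight $m-1$.
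\end{itemize}
By Lemmas~\ref{lem:initial} and~\ref{lem:rules}(b), an admissible tower $e$ satisfies $R_m(\eta)$ for each of its directions $\eta$ of weight $m$. The directions, together with the vectors $a$ of the sign pairs, generate $W_e\cap V_0$.

\begin{lemma}\label{lem:bounded}
There is a $t_0=t_0(N)$ such that an admissible tower with a nonzero symbol has at most $t_0$ shear pairs.
\end{lemma}

\begin{proof}
Form a forest on the directions, in which $a+\eta$ is a child of $\eta$. It has at most $3N$ roots, of weight at most $N+1$. Weights drop by one along each edge. No direction has weight $0$, since $R_0$ would kill all symbols. By Lemma~\ref{lem:rules}(d), each direction has fewer than $M$ children. So the size of the forest is bounded in terms of $N$.
\end{proof}

Let $\Phi^t(V)\subset Q(V)$ be the span of the symbols $\langle e;c\rangle$, over all cores and all admissible towers $e$ of height $t$. Then
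\[
Q(V)=\Phi^0(V)\supset\Phi^1(V)\supset\dots\supset\Phi^{n-s}(V)\supset\Phi^{n-s+1}(V)=0 .
\]
We define $E(V)=\Phi^{n-s}(V)$ if $n\geq s$, and $E(V)=0$ otherwise.

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
(a) Let $e$ be an admissible tower of height $n-s$ with nonzero symbol. No direction involves a sign pair, so we may move the sign pairs to the end, at the cost of a sign. Let $U$ be the span of their vectors. By Lemma~\ref{lem:rules}(c), the symbol is unchanged if we add the vector of one sign pair to the vector of another. Negating or permuting these vectors changes it by a sign. So, up to sign, it depends on the sign pairs only through $U$.

Choose a basis of $W$ in which the core is in Hermite normal form. Up to sign, the symbol is then determined by the following data:
\begin{enumerate}
\item[(i)] the basis of $W$, the vectors $a_i$ of the shear pairs, and the summand $U$;
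\item[(ii)] the matrix of the core, and the direction used by each shear pair.
\end{enumerate}
By Lemma~\ref{lem:bounded}, there are at most $C$ choices for (ii). The data (i) consist of $h\le2N+t_0$ vectors that form a basis of a complement of $U$. They fall into $g_n/g_{n-h}\le CN^{2hn}$ orbits under $\Gamma$. This proves (a).

(b) Let $e$ be admissible of height $t$ and put $W'=W_e$. Consider $\langle e;c\rangle$ modulo $\Phi^{t+1}(V)$. We may assume that $e$ has no direction of weight $0$.
\begin{itemize}
\item Adding a direction to some $c_j$ changes the symbol by a symbol with one more shear pair. Adding the vector of a sign pair does not change it, by Lemma~\ref{lem:rules}(c). So it depends only on the image of $c$ in $V/W'$.
\item Negating some $c_j$ changes it by a symbol with one more sign pair.
\item It is alternating and satisfies $R_2(0)$.
\item It is invariant under $\Gamma(V/W')$, which lifts to a subgroup of $\Gamma$ fixing $W'$ pointwise.
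\end{itemize}
By Theorem~\ref{thm:byk}, the class of $\langle e;c\rangle$ is a linear function of $[c]\in B(V/W')$. Also, $\langle e;c\rangle$ is the image of the generator $\langle e\rangle$ of $E(W')$ under the map $Q(W')\to Q(V)$ that appends the $v_1+c_j$. So appending lifts of bases gives a well-defined surjection
\[
\mu\colon\bigoplus_{W'}E(W')\otimes B(V/W')\longrightarrow\Phi^t(V)/\Phi^{t+1}(V),
\]
where $W'$ runs over orbit representatives of marked summands of rank $s+t$.

We claim that the coproduct is a left inverse of $\mu$. Let $e$ be any tower, and let $W''$ be a summand that contains the core but does not contain $W_e$. Let $i$ be the least index with $a_i\notin W''$. Then $v_1+a_i$ and $v_1+a_i'$ lie outside $W''$ and agree up to sign in $V/W''$. So the terms of $\Delta_{W''}\langle e;c\rangle$ cancel in pairs. Recall that summands not containing the core contribute nothing to \eqref{eq:grcoproduct}. It follows that, for $\rank W'=s+t$, the map $\overline\Delta_{W'}$ kills $\Phi^{t+1}(V)$, and $\overline\Delta_{W'}\circ\mu$ is the projection onto the summand indexed by $W'$. So $\mu$ is an isomorphism.

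(c) Suppose $x\in\Phi^t(V)$ is killed by all proper coproducts and $s+t<n$. The left inverse of $\mu$ shows that $x\in\Phi^{t+1}(V)$. By induction, $x\in E(V)$.
\end{proof}

\section{Top-dimensional cohomology}\label{sec:top}

In this section, we prove Theorems~\ref{thm:interior} and~\ref{thm:growth}. We first treat the one type that is left.

\begin{lemma}\label{lem:bottom}
Let $n\ge2$. The image of $\Yb_{\le(1,0)}(V)$ in $B(V)$ has dimension at most $N^{n-1}b(n-1)$. Every primitive element of $\Yb_{\le(1,0)}(V)$ maps to zero in $B(V)$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n\in X$ be a basis of $V$. Then $\xi=\sum x_i^*$ is an integral lift of $\chi$. Consider a symbol of a basis on which $\xi$ takes only the values $0$ and $1$. If $\xi(x_i)=\xi(x_j)=1$, inserting $x_i-x_j$ gives two such symbols with fewer values equal to $1$. Hence $[x_1,\dots,x_n]$ lies in $\sum_{\xi(x)=1}[x]\cdot\St(\ker\xi)$.

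Now consider all pairs $(x,\xi)$ in which $\xi$ lifts $\chi$ and $\xi(x)=1$. Any two are related by some $g\in\SL(V)$. If their vectors $x$ agree modulo $N$, we can correct $g$ by an element of $\SL(\ker\xi)$ so that it lies in $\Gamma$. So there are at most $N^{n-1}$ orbits of pairs. Choose representatives $(x,\xi_x)$. Every element of the image then has the form
\[
y=\sum_x[x]\cdot y_x,\qquad y_x\in B(\ker\xi_x).
\]
This proves the first claim. A line in $\ker\xi_{x'}$ is not marked. Since $N\ge3$, the lines $\Z x$ and $\Z x'$ of distinct representatives are not $\Gamma$-conjugate. So $\overline\Delta_{\Z x}(y)=[x]\otimes y_x$ under the isomorphism $\ker\xi_x\cong V/\Z x$. If $y$ is the image of a primitive element, then all $y_x$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Let $P\subset\Yb(V)$ be the subspace of primitive elements, and filter it by type. By Lemma~\ref{lem:bottom}, the lowest step maps to zero in $B(V)$. By Lemma~\ref{lem:AR}, only the stuck types give other nonzero graded pieces. By Proposition~\ref{prop:structure}(a) and (c), each of these has dimension at most $C^n$. Now apply Lemma~\ref{lem:lift}.
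\end{proof}

\begin{lemma}\label{lem:unmarked}
If $N$ is a power of a prime $p$, then the cokernel of $\Yb(V)\to B(V)$ has dimension at most $C\sum_{t=1}^{n-1}N^{t(n-t)}b(t)b(n-t)$.
\end{lemma}

\begin{proof}
Let $F_t\subset\St(V)$ be the span of the symbols with at most $t$ unmarked lines. Then $F_0=Y(V)$. Inserting an element of $X$ shows that $F_{n-1}=\St(V)$. Consider a symbol $[k_1,\dots,k_t,x_1,\dots,x_{n-t}]$ with $x_j\in X$, where the $k_i$ lie on unmarked lines. Let $K$ be the summand spanned rationally by the $k_i$.

If $K$ is marked, inserting an element of $K\cap X$ shows that the symbol lies in $F_{t-1}$. Otherwise $\chi(K)\subset p\Z/N$. Let $D$ be any complement of $K$, and let $x_j'$ be the projection of $x_j$ to $D$. Then $\chi(x_j')$ is a unit, so $x_j'$ lies on a marked line. Inserting $x_j'$ shows that we may replace $x_j$ by $x_j'$ modulo $F_{t-1}$. So the symbol lies in $F_{t-1}+\St(K)\cdot\St(D)$.

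We therefore need only one complement for each $\Gamma$-orbit of summands $K$. The image of $\St(K)\cdot\St(D)$ in $B(V)$ has dimension at most $b(t)b(n-t)$. Now apply \eqref{eq:orbits}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The lower bound is a standard argument; compare \cite{LS,Par}. Map $B(V)$ to the vector space on complete flags modulo $N$. Let $u$ be upper unitriangular. The apartment spanned by the columns of $u$ contains exactly one flag that is opposite to the standard flag modulo $p$. The reduction of that flag modulo $N$ determines $u$ modulo $N$. So $b(n)\ge N^{\binom n2}$.

Put $a(n)=b(n)N^{-\binom n2}\ge1$. Lemmas~\ref{lem:AR}, \ref{lem:bottom} and~\ref{lem:unmarked}, Proposition~\ref{prop:structure} and \eqref{eq:orbits} bound $b(n)$ for $n\ge2$. Since $\binom n2=\binom t2+t(n-t)+\binom{n-t}2$, the bound reads
\[
a(n)\le a(n-1)+\sum_{t=1}^nC^tN^{-\binom t2}a(n-t)+C\sum_{t=1}^{n-1}a(t)a(n-t).
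\]
The numbers $C^tN^{-\binom t2}$ are bounded, and $a(0)=a(1)=1$. So $a(n)\le C\sum_{t=1}^{n-1}a(t)a(n-t)$ after enlarging $C$. Comparison with the Catalan numbers gives $a(n)\le(4C)^{n-1}$.
\end{proof}

\section{Vanishing at non-Eisenstein ideals}\label{sec:hecke}

In this section, we show that all nonzero quotients of $B(V)$ are too large to come from interior cohomology. Let $E_{ij}$ be the elementary matrices. A {\bf Steinberg vector} in an $\SL_n(\Z)$-module is a nonzero vector $\xi$ such that
\[
\xi=E_{ij}\xi+E_{ji}\xi\qquad\text{for all }i\ne j .
\]
The symbol of the standard basis satisfies these equations and generates $\St_n$. So every nonzero quotient of $B(V)$ contains a Steinberg vector. In the next two lemmas, $\bk$ is algebraically closed.

\begin{lemma}\label{lem:cross}
Let $N'$ divide $N$ and be invertible in $\bk$. For $n$ large in terms of $N$, a $\bk[\SL_n(\Z/N')]$-module $S$ with a Steinberg vector $\xi$ has dimension at least $2^{n^2/3N^2}$.
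\end{lemma}

\begin{proof}
Let $f(n)$ be the least possible dimension. Put $c=N^2$. It suffices to show that $f(n)\ge(2^{n-1}-1)f(n-c)$ for $n\ge c+2$. We may assume that $\xi$ generates $S$.

Let $U$ be the abelian group of maps $x\mapsto x+\lambda(x)e_1$ with $\lambda(e_1)=0$. If $U$ acted trivially, then so would $\SL_n(\Z)$, and $\xi=2\xi$ would be zero. So the idempotent $\pi$ of some nontrivial character of $U$ is nonzero on $S$. This character has the form $\lambda\mapsto\zeta^{\lambda(z)}$, where $z\in(\Z/N')^n$ and $\zeta$ is a primitive $N'$th root of unity. It has at least $2^{n-1}-1$ conjugates under $\SL_{n-1}(\Z)$. Thus $\dim S\ge(2^{n-1}-1)\dim\pi S$.

For $g\in\SL_n(\Z)$, express $e_1$ and $z$ in the basis of columns of $g$. This assigns to each column a pair of coordinates in $(\Z/N')^2$. If columns $i$ and $j$ have the same nonzero pair, then $gE_{ij}$ and $gE_{ji}$ have fewer nonzero pairs than $g$, and $g\xi=gE_{ij}\xi+gE_{ji}\xi$. So $\pi g\xi\ne0$ for some $g$ with fewer than $c$ nonzero pairs. Choose $n-c$ columns of $g$ whose pairs are zero. The copy of $\SL_{n-c}(\Z)$ acting on these columns fixes $e_1$ and $z$ modulo $N'$, so it commutes with $\pi$. Then $\pi g\xi$ is a Steinberg vector for this subgroup, and $\dim\pi S\ge f(n-c)$.
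\end{proof}

\begin{lemma}\label{lem:large}
For $n$ large in terms of $N$, a simple $\bk[\SL_n(\Z/N)]$-module $S$ with a Steinberg vector $\xi$ has dimension at least $n^{n/4}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cross}, we may assume that $\bk$ has characteristic $\ell$ dividing $N$. Write $N=\ell^aN'$ with $\ell\nmid N'$. Then $S=S_1\otimes S_2$, where $S_1$ is a simple module for $\SL_n(\F_\ell)$ and $S_2$ is a module for $\SL_n(\Z/N')$. By Steinberg's theorem \cite{St}, $S_1$ is the restriction of a representation of the algebraic group $\SL_n$.

Decompose $\xi=\sum\xi_\mu$ according to the weights of $S_1$. Choose $\mu$ of maximal Euclidean norm with $\xi_\mu\ne0$. Suppose $\mu_i=\mu_j$, and let $\alpha$ be the corresponding root. Then $\mu+k\alpha$ has larger norm than $\mu$ for all $k\neq0$. On $S_1$, the operators $E_{ij}$ and $E_{ji}$ are the identity plus operators that shift weights by nonzero multiples of $\alpha$. Taking the $\mu$-component of the equation for $\xi$ therefore gives
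\[
\xi_\mu=(1\otimes E_{ij})\xi_\mu+(1\otimes E_{ji})\xi_\mu .
\]
Let $m$ be the largest number of equal coordinates of $\mu$. We have shown that $S_2$ contains a Steinberg vector for a copy of $\SL_m(\Z)$. If $m\ge n^{2/3}$, we conclude by Lemma~\ref{lem:cross}. Otherwise, the Weyl orbit of $\mu$ has at least $n!/m^n\ge n^{n/4}$ elements for $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
By Lemma~\ref{lem:large} and extension of scalars, every simple quotient of the $\SL_n(\Z/N)$-module $\rH^\nu(\Gamma_n(N);\F_\ell)$ has dimension at least $n^{n/4}$. By Theorem~\ref{thm:interior}, for $n\ge n_0(N)$ the submodule $\rH^\nu_!$ maps to zero in each of them. So $\rH^\nu_!$ lies in the radical.

The space $X_n(N)$ is a disjoint union of copies of the locally symmetric space of $\Gamma_n(N)$. The group $\SL_n(\Z/N)$ acts on each copy by the standard action composed with an automorphism. So $\rH^\nu_!(X_n(N);\F_\ell)$ also lies in the radical. The Hecke operators commute with $\SL_n(\Z/N)$, so $\rH^\nu(X_n(N);\F_\ell)_\fm$ is a direct summand. If $\fm$ is non-Eisenstein, this summand is contained in $\rH^\nu_!$. A direct summand contained in the radical is zero.
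\end{proof}

\section{Congruence towers and higher codimension}\label{sec:towers}

In this section, we pass from fixed level and large rank to fixed rank and large level. We then propagate our bounds to higher codimension.

\subsection{The dimension of completed homology}
Let $K$ be a uniform pro-$p$ group with ordered basis $k_1,\dots,k_\delta$. Let $\Omega=\F_p[[K]]$, with maximal ideal $I$. We recall from \cite[Chapter~7]{DDMS} that $\gr_I\Omega$ is the polynomial ring on the classes of the $k_i-1$. If $q$ is a power of $p$, then $K^q$ is a uniform normal subgroup with ordered basis $k_1^q,\dots,k_\delta^q$. The {\bf dimension} of a finitely generated $\Omega$-module $M$ is the Krull dimension of $\gr_IM$.

The relation between dimension and growth of coinvariants is well known \cite{EP}. We need a lower bound that is useful when $q$ is much smaller than $\delta$.

\begin{lemma}\label{lem:iwasawa}
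If $M\ne0$ is finitely generated of dimension $d$, then there is a constant $c_M$ such that, for all powers $q$ of $p$,
\[
4^{-\delta}q^d\le\dim_{\F_p}M_{K^q}\le c_M\,q^d .
\]
\end{lemma}

\begin{proof}
Since $k_i^q-1=(k_i-1)^q$, the ideal $I^{\delta q}$ kills $M_{K^q}$. The upper bound follows from the Hilbert--Samuel polynomial of $M$.

The module $\gr M$ is generated in degree zero, so it has a cyclic submodule of dimension $d$ generated in degree zero. That submodule contains a polynomial ring on $d$ of the variables. Hence, for all $t\geq1$,
\[
\dim M/I^tM\ge\binom{t+d-1}{d}\ge(t/\delta)^d .
\]
Let $J$ be the maximal ideal of $\F_p[[K^q]]$. Then $J\subset I^q$. By Nakayama's lemma, $M$ is generated over $\F_p[[K^q]]$ by $\dim M_{K^q}$ elements. Therefore
\[
q^d\le\dim M/I^{\delta q}M\le\dim M/J^\delta M\le\binom{2\delta-1}{\delta}\dim M_{K^q}\le 4^\delta\dim M_{K^q}.\qedhere
\]
\end{proof}

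\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Put $r_0=1$ if $p$ is odd and $r_0=2$ if $p=2$. The level $p^{r_0}$ subgroup $K\subset\SL_n(\Z_p)$ is uniform of dimension $\delta=n^2-1$. Put
\[
M=\Omega\otimes_{\Z[\Gamma_n(p^{r_0})]}\St_n .
\]
This is finitely generated, by Theorem~\ref{thm:byk}. For $q=p^{r-r_0}$ we have $M_{K^q}=\rH^\nu(\Gamma_n(p^r);\F_p)$. Let $d_p(n)$ be the dimension of $M$. Lemma~\ref{lem:iwasawa} gives the growth rate, and the lower bound in Theorem~\ref{thm:growth} gives $d_p(n)\ge\binom n2$.

Now fix $r>r_0$. Lemma~\ref{lem:iwasawa} and the upper bound in Theorem~\ref{thm:growth} give
\[
p^{(r-r_0)d_p(n)}\le4^{n^2}\,C(p^r)^n\,p^{r\binom n2}.
\]
Hence $\limsup_nd_p(n)/n^2\le(r/2+\log_p4)/(r-r_0)$. Let $r\to\infty$.
\end{proof}

\subsection{Higher codimension}\label{sec:codim}
We use the Koszul complex of \cite[\S3.3]{MNP}. Its terms are
\[
\mathcal K_a(V)=\bigoplus_{V=L_1\oplus\dots\oplus L_a\oplus D}\St(D),
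\]
where the lines $L_i$ are unordered, and its differential multiplies one line into $\St(D)$. Its homology is $\Tor_a^\bA(\bk,\St)(V)$. Over $\Z$ its terms are free. So $(\mathrm F_j)$ implies that there is an $m_0$, independent of $\bk$, such that $\mathcal K_*(V)$ is exact in degrees at most $j$ whenever $\rank V>m_0$.

Br\"uck--Miller--Patzt--Sroka--Wilson \cite[Theorem~A]{BMPSW} extend Bykovskii's presentation to an exact sequence $\mathcal M_2\to\mathcal M_1\to\mathcal M_0\to\St\to0$. Each generator of $\mathcal M_i$ is a configuration of lines in a summand of rank at most $4$, together with a decomposition of a complement into lines. So the $\mathcal M_i$ are $\bA$-modules induced from ranks at most $4$. Induced modules have no higher $\Tor$ \cite[\S3.3]{MNP}. This proves $(\mathrm F_2)$, with $m_0=4$.

Put $H_j(V)=\rH_j(\Gamma(V);\St(V))$ and $\beta_j(n)=\dim H_j(V)/g_n$. The next proposition is a numerical form of the spectral sequence argument in \cite[\S5]{MNP}.

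\begin{proposition}\label{prop:convolution}
Assume $(\mathrm F_j)$. There is a constant $c$, independent of $n$, $N$ and $\bk$, such that
\[
\beta_j(n)\le c\sum_{n-c\le n_0+\dots+n_j\le n}\beta_0(n_0)\cdots\beta_0(n_j).
\]
\end{proposition}

\begin{proof}
The product of symbols induces associative maps $H_j(V')\otimes B(V'')\to H_j(V'\oplus V'')$. Let $D_j(V)$ be the quotient of $H_j(V)$ by the images of these maps with $\rank V''=1$. Put $\kappa_j(n)=\dim D_j(V)/g_n$.

Filter $H_j(V)$ by the images of the products with $\rank V'\le m$. The $m$th graded piece is a quotient of a sum of $g_n/(g_mg_{n-m})$ terms $D_j(V')\otimes B(V'')$. So
\begin{equation}\label{eq:conv}
\beta_j(n)\le\sum_{m=0}^n\kappa_j(m)\beta_0(n-m).
\end{equation}
For $m\le m_0$, the numbers $\kappa_j(m)\le\beta_j(m)$ are bounded independently of $N$ and $\bk$. This is because $\St_m$ has a resolution by finitely generated free $\Z[\GL_m(\Z)]$-modules, being the dualizing module of a finite index subgroup with a finite classifying space.

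Now let $V$ have rank $m>m_0$. Consider the spectral sequence $E^1_{ab}=\rH_b(\Gamma;\mathcal K_a(V))$. Its abutment vanishes in degree $j$, and $E^2_{0j}=D_j(V)$. Since $N\geq3$, the stabilizer in $\Gamma$ of a summand of $\mathcal K_a(V)$ is $\Gamma(D)$. So Shapiro's lemma gives $\dim E^1_{ab}\le g_m\beta_b(m-a)$. As $E^2_{0j}$ is killed by incoming differentials, we get
\[
\kappa_j(m)\le\sum_{a=2}^{j+1}\beta_{j+1-a}(m-a).
\]
Substitute this into \eqref{eq:conv} and use induction on $j$, noting that $\beta_0(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
The tuples in Proposition~\ref{prop:convolution} satisfy $\sum n_i^2\ge n^2/(j+1)-O(n)$, and their number is polynomial in $n$.

(a) Theorem~\ref{thm:growth} gives $\beta_0(m)\le C^mN^{-m^2/2}$. So $\beta_j(n)\le C^nN^{-n^2/(2j+2)}$. Multiply by $g_n$.

(b) Take $N=p^r$ and $\bk=\F_p$. By Theorem~\ref{thm:tower}, for each $m$ we have $\beta_0(m)=O(p^{-r\gamma(m)})$ as $r\to\infty$, where $\gamma(m)=(\frac12+o(1))m^2$. So $\beta_j(n)=O(p^{-r\gamma})$ with $\gamma\ge n^2/(2j+2)-o(n^2)$. Multiply by $g_n$.

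(c) The action of $\Gamma$ on $\cT(V)$ gives an exact sequence
\[
\rH_i^\Gamma(\cT(V))\to\rH_i(\Gamma)\to H_{i-n+1}(V).
\]
By (b), the last term has dimension $O(g_nN^{-(n-1)})$ for $n$ large. We bound the first term as in \cite{ABFG}. The stabilizer in $\Gamma$ of a flag is an extension of a Levi part $\Gamma_L$ by a unipotent part $\Gamma_U$. The total Betti number of $\Gamma_U$ is at most $2^{\dim U}$. So each Betti number of the stabilizer is $O([L(\Z):\Gamma_L])$. There are $g_n/([L(\Z):\Gamma_L]N^{\dim U})$ orbits of flags of the given shape, and $\dim U\ge n-1$. Hence the first term also has dimension $O(g_nN^{-(n-1)})$.
\end{proof}

\section{A conjecture and a question}\label{sec:questions}

The stability conjecture of \cite{MNP}, combined with Theorem~\ref{thm:growth}, would give the square-root bound in every codimension at odd prime level. We expect Theorem~\ref{thm:interior} to extend as well.

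\begin{conjecture}
For all $N\ge3$ and $j\ge0$, there is a constant $C$ such that $\dim\rH^{\nu-j}_!(\Gamma_n(N);\bk)\le C^n$ for every field $\bk$ and every $n\ge2$.
\end{conjecture}

Our proof needs $n$ to be large compared with $N$, because both Lemma~\ref{lem:AR} and Lemma~\ref{lem:initial} correct the value of $\chi$ by adding about $N$ vectors. The conjecture of Calegari--Geraghty predicts that this dependence is unnecessary.

\begin{question}
Can $n_0$ in Theorem~\ref{thm:hecke} be taken independent of $N$? Is $d_p(n)=\binom n2+O(n)$, uniformly in $p$?
\end{question}

\end{document}
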